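\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[breaklinks]{hyperref}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Mat}{\mathbb{M}_N}
\newcommand{\Sq}{\mathcal{S}}
\newcommand{\Rz}{\mathcal{R}}
\newcommand{\Nn}{\mathsf{N}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rank}{rank}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Markov chains and the Euclidean distortion\\ of finite subsets of $L_p$}
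\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $1<p<\infty$, each $n$-point subset of $L_p$ is shown to embed into Hilbert space with distortion $O_p\bigl((\log n)^{|1/p-1/2|}\bigr)$. This bound is sharp, and it answers a question going back to Johnson and Lindenstrauss. The same bound is obtained for the Schatten class $S_p$.
\end{abstract}

\tableofcontents

\section{Introduction}

The Euclidean distortion of a metric space $(M,d)$, denoted $c_2(M)$, is the infimum of those $D\ge 1$ for which some mapping $f$ from $M$ to a Hilbert space satisfies $d(x,y)\le \|f(x)-f(y)\|\le Dd(x,y)$ for all $x,y\in M$. By John's theorem, a $k$-dimensional normed space $X$ has $c_2(X)\le \sqrt k$. In 1978 Lewis~\cite{Lew} proved that if $X$ is a subspace of $L_p$ then
\begin{equation}\label{eq:lewis}
c_2(X)\le k^{\left|\frac1p-\frac12\right|},
\end{equation}
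and Tomczak-Jaegermann~\cite{TJ} extended this to subspaces of the Schatten class $S_p$, i.e., the space of compact operators on $\ell_2$ whose singular values are $p$-summable.

The Ribe program~\cite{Bou86} seeks counterparts of such theorems for finite metric spaces, with the logarithm of the cardinality playing the role of the dimension. For a Banach space $X$ write
$$
c_2^n(X)\eqdef\sup\left\{c_2(M):\ M\subseteq X,\ |M|\le n\right\}.
$$
The question whether the theorems of John and Lewis survive this translation goes back to Johnson and Lindenstrauss~\cite{JL}; see~\cite{CNR,NR} for its history. For John's theorem the answer is negative: the worst Euclidean distortion of an $n$-point metric space has order $\log n$, by work of Bourgain~\cite{Bou85} and Linial, London and Rabinovich~\cite{LLR}. Here we show that for Lewis' theorem the answer is positive.

\begin{theorem}[Metric Lewis theorem]\label{thm:main}
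For every $p\in(1,\infty)$ there exists $C_p<\infty$ with the following property. Let $X$ be $L_p$ or $S_p$, or more generally a quotient of a closed subspace of one of them. Then for all $n\ge 2$,
\begin{equation}\label{eq:main}
c_2^n(X)\le C_p(\log n)^{\left|\frac1p-\frac12\right|}.
\end{equation}
\end{theorem}

Known examples, recalled in Section~\ref{sec:lower}, match this bound. We therefore have:

\begin{corollary}\label{cor:sharp}
For every $p\in (1,\infty)$ and $n\ge 2$,
$$
c_2^n(L_p)\asymp_p c_2^n(S_p)\asymp_p (\log n)^{\left|\frac1p-\frac12\right|}.
$$
\end{corollary}
Throughout, the constants implicit in $\lesssim$ and $\asymp$ depend only on the indicated subscripts.

For $1\le p<2$, Arora, Lee and Naor~\cite{ALN} proved that $c_2^n(L_p)\lesssim\sqrt{\log n}\log\log n$. Chang, Naor and Ren~\cite{CNR} improved this to $\sqrt{\log n}$, which is sharp when $p=1$. For fixed $p>2$, Naor and Ren~\cite{NR} obtained the bound $(\log n)^{1/2+o(1)}$. To the best of our knowledge, there was no $p\ne 2$ for which $c_2^n(L_p)$ was known to be $o(\sqrt{\log n})$. Together with~\cite{CNR}, Corollary~\ref{cor:sharp} determines the growth rate of $c_2^n(L_p)$ for every $p\in[1,\infty)$.

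Corollary~\ref{cor:sharp} also bears on Mendel's question~\cite{Men} about quantitative dichotomies for finite subsets of $L_p$. Taking Hilbert space as the host, we see that for $p\in(1,\infty)\smallsetminus\{2\}$ no such dichotomy can guarantee distortion growing faster than $(\log n)^{|1/p-1/2|}$. In particular, no positive power of $\log n$ works for all $p$.

\subsection{Markov chains at all time scales}

The embeddings of~\cite{ALN,CNR,NR} are assembled from mappings that each handle one scale of distances. The Laakso graphs show why this approach stops at $\sqrt{\log n}$: each of their scales is Euclidean up to a constant factor, but their Euclidean distortion has order $\sqrt{\log n}$. To do better one has to use a property of $L_p$ that relates different scales to each other.

Markov convexity is such a property. It was introduced by Lee, Naor and Peres~\cite{LNP}, and Mendel and Naor~\cite{MN} proved that it characterizes the Banach spaces that can be renormed to be uniformly convex of power type $q$. For $L_q$, $q\ge 2$, it says that every $L_q$-valued Markov chain $\{Z_t\}_{t\in \Z}$ satisfies
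\begin{equation}\label{eq:markov}
\sum_{k=0}^\infty\sum_{t\in \Z}\frac{\E\bigl\|Z_t-\widetilde Z_t(t-2^k)\bigr\|^q}{2^{kq}}\lesssim_q\sum_{t\in \Z}\E\|Z_t-Z_{t-1}\|^q,
\end{equation}
where $\widetilde Z(s)$ is a copy of the chain that splits off from it at time $s$. Each individual value of $k$ is controlled by the triangle inequality. The content of~\eqref{eq:markov} is that \emph{all the time scales together cost no more than a single step}. Mendel and Naor applied this principle to one explicit chain, and deduced that the Laakso graphs are badly distorted in $L_q$.

We work with the chain that duality associates with an arbitrary obstruction to Euclidean embeddability. This chain is reversible, so it moves diffusively, and~\eqref{eq:markov} itself is not the inequality that we need. We use Theorem~\ref{thm:square} below, which resembles it in bounding all the time scales together. The setting is as follows.

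Let $\mu$ be a probability measure of full support on a finite set $V$. By a \emph{generator} we mean an operator of the form
\begin{equation}\label{eq:generator}
\Lambda f(x)=\sum_{y\in V}\kappa(x,y)\bigl(f(x)-f(y)\bigr),\qquad \kappa\ge 0,\quad \mu(x)\kappa(x,y)=\mu(y)\kappa(y,x).
\end{equation}
Thus $\Lambda$ is positive semidefinite on $L_2(\mu)$, and $\{e^{-s\Lambda}\}_{s\ge 0}$ is the semigroup of a reversible Markov chain. We call $\Lambda$ irreducible if its kernel consists of the constants. Negative powers of an irreducible generator are defined to be $0$ on the constants.

\begin{definition}\label{def:network}
Let $(V,E)$ be a finite graph without loops or isolated vertices, where parallel edges are allowed. Give each $e\in E$ an orientation $(e^-,e^+)$, a length $\ell(e)>0$ and a mass $m(e)>0$, with $\sum_{e\in E}m(e)=1$. Write
$$
\mu(x)\eqdef\frac12\sum_{e\ni x}m(e)\qquad\text{and}\qquad \nabla f(e)\eqdef\frac{f(e^+)-f(e^-)}{\ell(e)}.
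$$
A \emph{network} consists of these data and an irreducible generator $\Delta$ on $(V,\mu)$ such that
\begin{equation}\label{eq:domination}
\forall\, f:V\to \R,\qquad \|\nabla f\|_{L_2(m)}^2\le \langle f,\Delta f\rangle_\mu .
\end{equation}
We denote by $\nabla^*$ the adjoint of $\nabla:L_2(\mu)\to L_2(m)$, and we set $T\eqdef\nabla\Delta^{-1}\nabla^*$.
\end{definition}

These operators are real matrices, so they also act on vector-valued functions. Theorem~\ref{thm:main} follows by duality from the following estimate.

\begin{theorem}\label{thm:network}
Let $p$ and $X$ be as in Theorem~\ref{thm:main}. For every network with at most $n$ vertices and every $F:E\to X$,
$$
\sum_{e\in E}m(e)\|TF(e)\|_X\lesssim_p (\log n)^{\left|\frac1p-\frac12\right|}\max_{e\in E}\|F(e)\|_X .
$$
\end{theorem}

Let $\Mat$ denote the complex $N\times N$ matrices, and let $\|\cdot\|_p$ denote the Schatten norm. For operator-valued functions $g,h$ on a finite measure space $(Z,\sigma)$ write
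$$
\|g\|_{L_p(\sigma)}\eqdef\Bigl(\sum_{z\in Z}\sigma(z)\|g(z)\|_p^p\Bigr)^{1/p}\qquad\text{and}\qquad \langle g,h\rangle_\sigma\eqdef\sum_{z\in Z}\sigma(z)\Tr\bigl(g(z)h(z)^*\bigr).
$$
Running the chain of a network for a random time of order $t$ gives the averaging operator
\begin{equation}\label{eq:Q}
Q_t\eqdef(I+t\Delta)^{-2}=\int_0^\infty\frac{s}{t^2}e^{-s/t}\,e^{-s\Delta}\,ds .
\end{equation}
For $F:E\to\Mat$, the function $Q_t\nabla^*F$ measures the drift that $F$ retains at time scale $t$. We collect all the time scales into a single operator $\Sq F(x):L_2((0,\infty);\C^N)\to \C^N$, given by
$$
\Sq F(x)\xi\eqdef\int_0^\infty (Q_t\nabla^*F)(x)\,\xi(t)\,dt .
$$
It is well defined because $\nabla^*F$ has mean zero. When $N=1$, the norm of $\Sq F(x)$ is the square function $\bigl(\int_0^\infty|Q_t\nabla^*F(x)|^2dt\bigr)^{1/2}$.

\begin{theorem}\label{thm:square}
For every network there exists a weight $w:E\to[1,\infty)$ with
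\begin{equation}\label{eq:weight}
\sum_{e\in E}m(e)w(e)\le 1+\frac14\log|V|,
\end{equation}
such that for all $1<p<2<q<\infty$, all $N\in \N$ and all $F:E\to\Mat$,
\begin{align}
\|\Sq F\|_{L_q(\mu)}&\lesssim_q\|F\|_{L_q(m)},\label{eq:square q}\\
\|\Sq F\|_{L_p(\mu)}&\lesssim_p\bigl\|w^{\frac1p-\frac12}F\bigr\|_{L_p(m)}.\label{eq:square p}
\end{align}
\end{theorem}

\subsubsection{Overview of the proof of Theorem~\ref{thm:main}}

The bilinear form of $T$ equals $3\langle \Sq F,\Sq G\rangle_\mu$. If $F$ and $G$ take values in dual Schatten classes, then one of them is covered by~\eqref{eq:square q}, with no loss, and the other by~\eqref{eq:square p}. So the factor $(\log n)^{|1/p-1/2|}$ is paid only once. This reduction is carried out in Section~\ref{sec:reduction}.

Both parts of Theorem~\ref{thm:square} rest on a decomposition of positive matrix-valued functions, obtained in Section~\ref{sec:obstacle} by solving an obstacle problem. When it is applied to $\Delta^{1/2}$ it bounds the Riesz transform $\nabla\Delta^{-1/2}$, and this leads to~\eqref{eq:square q} in Section~\ref{sec:q}. When it is applied to $\Delta$ it gives a maximal inequality. In Section~\ref{sec:p} we let $w(e)-1$ be the amount of entropy that the chain dissipates across $e$ over its entire lifetime, up to normalization and in the Hellinger sense. The maximal inequality then yields a weak type $(1,1)$ estimate for $\Sq$ with weight $\sqrt w$, and~\eqref{eq:square p} follows by interpolation.

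Several of these ingredients are borrowed. When equality holds in~\eqref{eq:domination}, $T$ is the transfer current matrix of an electrical network. Schild, Rao and Srivastava~\cite{SRS} proved that its entrywise absolute value has norm $O(\log^2n)$, and Gurel-Gurevich, Nachmias and Sachdeva~\cite{GNS} improved this to $O(\log n)$ using the entropy of the heat kernel. Lemma~\ref{lem:entropy} is a form of their computation; see also~\cite{BDKY}. Interpolating their bound with the Hilbertian one would lead to twice the exponent in~\eqref{eq:main}. The idea of bounding a Riesz transform through an obstacle problem for $\Delta^{1/2}$ is due to Ouyang, Spector and Stockdale~\cite{OSS}, and we claim no novelty for the method of Section~\ref{sec:obstacle}. Proposition~\ref{prop:maximal} is a version of Yeadon's maximal ergodic inequality~\cite{Yea}. Estimating a square function by the geometric mean of a maximal function and an integrable function goes back to Stein~\cite{Ste}. The recent preprints~\cite{GNS,OSS} are cited from memory, and everything that we take from them is proved below. The only substantial result that the proof of Theorem~\ref{thm:main} quotes is the multiplier theorem stated as Theorem~\ref{thm:multiplier}.

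\section{From Markov chains to embeddings}\label{sec:reduction}

In this section we deduce Theorem~\ref{thm:network} and Theorem~\ref{thm:main} from Theorem~\ref{thm:square}. For every $\lambda>0$ we have $\int_0^\infty(1+t\lambda)^{-4}dt=1/(3\lambda)$. Since the range of $\nabla^*$ is orthogonal to the constants, it follows that for all $F,G:E\to\Mat$,
\begin{equation}\label{eq:identity}
3\langle\Sq F,\Sq G\rangle_\mu=3\int_0^\infty\langle Q_t\nabla^*F,Q_t\nabla^*G\rangle_\mu\,dt=\langle\Delta^{-1}\nabla^*F,\nabla^*G\rangle_\mu=\langle TF,G\rangle_m .
\end{equation}
Write $\Rz\eqdef\nabla\Delta^{-1/2}$, so that $T=\Rz\Rz^*$. Applying~\eqref{eq:domination} to the real and imaginary parts of each matrix entry, and then using~\eqref{eq:identity}, we get
\begin{equation}\label{eq:L2}
\|\Rz g\|_{L_2(m)}\le\|g\|_{L_2(\mu)}\qquad\text{and}\qquad\|\Sq F\|_{L_2(\mu)}\le\|F\|_{L_2(m)} .
\end{equation}

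\begin{proof}[Proof of Theorem~\ref{thm:network}]
Fix $1<r\le 2\le q<\infty$ with $\frac1r+\frac1q=1$ and $p\in\{r,q\}$. Suppose that $F,G:E\to\Mat$ satisfy $\|F(e)\|_q\le 1$ and $\|G(e)\|_r\le 1$ for all $e\in E$. By~\eqref{eq:identity}, H\"older's inequality and Theorem~\ref{thm:square} (or~\eqref{eq:L2} if $p=2$),
$$
|\langle TF,G\rangle_m|\le 3\|\Sq F\|_{L_q(\mu)}\|\Sq G\|_{L_r(\mu)}\lesssim_p\Bigl(\sum_{e\in E}m(e)w(e)^{1-\frac r2}\Bigr)^{1/r}\le\Bigl(1+\frac14\log n\Bigr)^{\frac1r-\frac12}.
$$
The last step uses Jensen's inequality and~\eqref{eq:weight}. Taking the supremum over $G$ proves the theorem for $X=(\Mat,\|\cdot\|_q)$. Since $T$ is self-adjoint, taking the supremum over $F$ proves it for $X=(\Mat,\|\cdot\|_r)$. The constants do not depend on $N$.

Finite matrices are dense in $S_p$, so the theorem holds for $S_p$. Finitely many elements of $L_p$ can be approximated by elements of an isometric copy of $\ell_p^N$, which is the diagonal of $(\Mat,\|\cdot\|_p)$, so it holds for $L_p$. The estimate is inherited by subspaces. Finally, if it holds for $Y$ and $\pi:Y\to X$ is a quotient map, lift each $F(e)$ to some $\widetilde F(e)\in Y$ of almost the same norm, and use $TF=\pi\circ T\widetilde F$.
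\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $M\subseteq X$ with $2\le |M|\le n$, and assume that $1\le D<c_2(M)$. For $e=\{x,y\}\in\binom M2$ write $d_e=\|x-y\|_X$. We begin with the duality argument of~\cite{LLR}. The squares of the Euclidean semimetrics on $M$ form a closed convex cone in $\R^{\binom M2}$, and this cone misses the box $\prod_e[d_e^2,D^2d_e^2]$. Separate the two by a linear functional, and split the functional into its positive and negative parts. We obtain $a_e,b_e\ge 0$ such that
\begin{equation}\label{eq:dual}
\forall\, f:M\to\R,\qquad\sum_{e=\{x,y\}}a_e(f(x)-f(y))^2\le\sum_{e=\{x,y\}}b_e(f(x)-f(y))^2,
\end{equation}
while $A\eqdef\sum_ea_ed_e^2$ and $B\eqdef\sum_eb_ed_e^2$ satisfy $A>D^2B$. After adding the same small constant to all of the $a_e$ and $b_e$, we may assume that they are positive.

Let $V=M$, and let $E=E_a\sqcup E_b$ consist of two arbitrarily oriented copies of $\binom M2$. Define
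$$
m(e)=\frac{a_ed_e^2}{2A},\quad\ell(e)=\frac{d_e}{\sqrt A}\quad(e\in E_a),\qquad\qquad m(e)=\frac{b_ed_e^2}{2B},\quad\ell(e)=\frac{d_e}{\sqrt B}\quad(e\in E_b).
$$
Thus $m(E_a)=m(E_b)=\frac12$. Set $\Delta=2\nabla^*\one_{E_b}\nabla$. This is the irreducible generator with $\kappa(x,y)=b_{\{x,y\}}/\mu(x)$, and $\langle f,\Delta f\rangle_\mu$ is the right hand side of~\eqref{eq:dual}. Since $\|\nabla f\|_{L_2(m)}^2$ is the average of the two sides of~\eqref{eq:dual}, condition~\eqref{eq:domination} holds, and we have a network.

Let $\iota:M\to X$ be the inclusion. Then $\|\nabla \iota(e)\|_X$ equals $\sqrt A$ on $E_a$ and $\sqrt B$ on $E_b$. Moreover, $\nabla\iota=\nabla\Delta^{-1}\Delta\iota=2T(\one_{E_b}\nabla\iota)$. By Theorem~\ref{thm:network},
$$
\frac{\sqrt A}{2}\le\sum_{e\in E}m(e)\|\nabla\iota(e)\|_X\lesssim_p(\log n)^{\left|\frac1p-\frac12\right|}\sqrt B .
$$
Since $D<\sqrt{A/B}$, this proves~\eqref{eq:main}.
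\end{proof}

\section{An obstacle problem for matrix-valued functions}\label{sec:obstacle}

From now until the end of Section~\ref{sec:p} we fix a network and $N\in \N$. Inequalities between Hermitian matrices refer to the positive semidefinite order, and inequalities between matrix-valued functions are pointwise.

\subsection{Counting singular values}

Let $g$ be a function on a finite measure space $(Z,\sigma)$ whose values are operators from a Hilbert space to $\C^N$. For $\lambda\ge 0$ write
$$
\Nn_\lambda(g)\eqdef\sum_{z\in Z}\sigma(z)\cdot\#\{\text{singular values of $g(z)$ that exceed $\lambda$}\}.
$$
Thus $\Nn_0(g)=\sum_z\sigma(z)\rank g(z)$. The function $\Nn_\lambda$ is lower semicontinuous, and we have the standard relations
\begin{equation}\label{eq:counting}
\Nn_{\lambda+\lambda'}(g+g')\le\Nn_\lambda(g)+\Nn_{\lambda'}(g'),\qquad \Nn_\lambda(g)\le\frac{\|g\|_{L_2(\sigma)}^2}{\lambda^2},\qquad\|g\|_{L_p(\sigma)}^p=p\int_0^\infty\lambda^{p-1}\Nn_\lambda(g)\,d\lambda .
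\end{equation}
The first of these is Weyl's inequality for the singular values of a sum. We need the following weighted form of the Marcinkiewicz interpolation theorem.

\begin{lemma}\label{lem:interpolation}
Let $(Z,\sigma)$ and $(Z',\sigma')$ be finite measure spaces, $\rho:Z\to(0,\infty)$ and $K>0$. Let $U$ be a linear map that takes functions $g:Z\to\Mat$ to operator-valued functions on $Z'$ as above. Assume that $\|Ug\|_{L_2(\sigma')}\le\|g\|_{L_2(\sigma)}$ for all $g$, and that
$$
g\ge 0\ \text{ and }\ \lambda>0\implies\Nn_\lambda(Ug)\le\frac K\lambda\|\rho g\|_{L_1(\sigma)} .
$$
Then $\|Ug\|_{L_p(\sigma')}\lesssim_{p,K}\bigl\|\rho^{\frac2p-1}g\bigr\|_{L_p(\sigma)}$ for all $p\in(1,2)$ and all $g:Z\to\Mat$.
\end{lemma}

\begin{proof}
Any $g$ can be written as $g_1-g_2+i(g_3-g_4)$ with $g_j\ge 0$ and $\|g_j(z)\|_p\le\|g(z)\|_p$. So we may assume that $g\ge 0$. Let $s_1(z),\ldots,s_N(z)$ be the eigenvalues of $g(z)$. Given $\lambda>0$, split $g(z)$ according to whether these eigenvalues exceed $\lambda\rho(z)$. By~\eqref{eq:counting} and our assumptions,
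$$
\Nn_{2\lambda}(Ug)\le\sum_{z\in Z}\sigma(z)\sum_{j=1}^N\left(\frac{K\rho(z)s_j(z)}{\lambda}\one_{\{s_j(z)>\lambda\rho(z)\}}+\frac{s_j(z)^2}{\lambda^2}\one_{\{s_j(z)\le\lambda\rho(z)\}}\right).
$$
Multiplying by $p2^p\lambda^{p-1}$ and integrating over $\lambda$ gives
\[
\|Ug\|_{L_p(\sigma')}^p\le p2^p\left(\frac K{p-1}+\frac1{2-p}\right)\sum_{z\in Z}\sigma(z)\rho(z)^{2-p}\sum_{j=1}^Ns_j(z)^p.\qedhere
\]
\end{proof}

\subsection{The decomposition}

The next lemma splits a positive function into a bounded part and a part that has a potential of small rank.

\begin{lemma}\label{lem:obstacle}
Let $\Lambda$ be a generator on $(V,\mu)$, and fix $\lambda,\e>0$. For every $g:V\to\Mat$ with $g\ge 0$ there exist $u,\nu:V\to\Mat$ such that
$$
g=\nu+(\Lambda+\e)u,\qquad u\ge 0,\qquad 0\le\nu\le\lambda I,
$$
and
\begin{equation}\label{eq:obstacle}
\Nn_0(u)\le\frac{\|g\|_{L_1(\mu)}}{\lambda},\qquad\|\nu\|_{L_2(\mu)}^2\le\lambda\|g\|_{L_1(\mu)} .
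\end{equation}
\end{lemma}

\begin{proof}
The functional
$$
J(u)=\frac12\langle(\Lambda+\e)u,u\rangle_\mu+\langle\lambda I-g,u\rangle_\mu
$$
is continuous and coercive on the Hermitian-valued functions. Let $u$ minimize it over the closed cone $\{u\ge 0\}$, and define $\nu=g-(\Lambda+\e)u$. The gradient of $J$ at $u$ is $\lambda I-\nu$. Perturbing $u$ by an arbitrary nonnegative function shows that $\lambda I-\nu\ge 0$, and rescaling $u$ shows that $\langle\lambda I-\nu,u\rangle_\mu=0$. If the product of two positive semidefinite matrices has trace zero then the product vanishes. Hence $(\lambda I-\nu(x))u(x)=0$ for all $x\in V$.

Fix $x\in V$, let $P$ be the orthogonal projection onto the range of $u(x)$, and write $P^\perp=I-P$. We have shown that $\nu(x)P=\lambda P$. Since $\nu(x)$ is Hermitian, this gives $\nu(x)=\lambda P+P^\perp\nu(x)P^\perp$. As $P^\perp u(x)=0$, it follows from~\eqref{eq:generator} that
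$$
P^\perp\nu(x)P^\perp=P^\perp g(x)P^\perp+\sum_{y\in V}\kappa(x,y)P^\perp u(y)P^\perp\ge 0 .
$$
Thus $\lambda P\le\nu(x)\le\lambda I$. In particular, $\lambda\rank u(x)\le\Tr\nu(x)$ and $\Tr(\nu(x)^2)\le\lambda\Tr\nu(x)$. To deduce~\eqref{eq:obstacle}, note that $\Lambda u$ has mean zero, and therefore
\[
\sum_{x\in V}\mu(x)\Tr\nu(x)=\sum_{x\in V}\mu(x)\Tr\bigl(g(x)-\e u(x)\bigr)\le\|g\|_{L_1(\mu)}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:riesz}
For every $p\in(1,2)$ and $g:V\to\Mat$ we have $\|\Rz g\|_{L_p(m)}\lesssim_p\|g\|_{L_p(\mu)}$.
\end{proposition}

\begin{proof}
The formula $\Delta^{1/2}=\frac1{2\sqrt\pi}\int_0^\infty(I-e^{-s\Delta})s^{-3/2}ds$ shows that $\Delta^{1/2}$ is a generator. Write $\Rz_\e=\nabla(\Delta^{1/2}+\e)^{-1}$. By~\eqref{eq:domination}, $\Rz_\e$ is a contraction from $L_2(\mu)$ to $L_2(m)$. Since $\nabla$ annihilates the constants, $\Rz_\e\to\Rz$ as $\e\to 0$.

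Take $g\ge 0$ and $\lambda>0$, and apply Lemma~\ref{lem:obstacle} with $\Lambda=\Delta^{1/2}$. Then $\Rz_\e g=\nabla u+\Rz_\e\nu$. By the definition of $\mu$,
$$
\Nn_0(\nabla u)\le\sum_{e\in E}m(e)\bigl(\rank u(e^+)+\rank u(e^-)\bigr)=2\Nn_0(u).
$$
Hence, by~\eqref{eq:counting} and~\eqref{eq:obstacle},
$$
\Nn_\lambda(\Rz_\e g)\le 2\Nn_0(u)+\frac{\|\nu\|_{L_2(\mu)}^2}{\lambda^2}\le\frac3\lambda\|g\|_{L_1(\mu)} .
$$
By lower semicontinuity the same bound holds for $\Nn_\lambda(\Rz g)$. In view of~\eqref{eq:L2}, Lemma~\ref{lem:interpolation} with $\rho\equiv 1$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:maximal}
For every $g:V\to\Mat$ with $g\ge 0$ and every $\lambda>0$, there exist orthogonal projections $\{P(x)\}_{x\in V}$ such that $\Nn_0(P)\le\|g\|_{L_1(\mu)}/\lambda$ and
$$
\forall\, x\in V,\ \forall\, t>0,\qquad P(x)^\perp\,Q_tg(x)\,P(x)^\perp\le 2\lambda I .
$$
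\end{proposition}

\begin{proof}
The resolvent $R_t=(I+t\Delta)^{-1}=\int_0^\infty\frac1te^{-s/t}e^{-s\Delta}ds$ is a stochastic matrix, and $R_t\Delta=(I-R_t)/t$. Apply Lemma~\ref{lem:obstacle} with $\Lambda=\Delta$. For $0<t\le 1/\e$,
$$
R_tg=R_t\nu+\frac ut-\Bigl(\frac1t-\e\Bigr)R_tu\le\lambda I+\frac ut .
$$
So the projection $P_\e(x)$ onto the range of $u(x)$ satisfies $P_\e(x)^\perp R_tg(x)P_\e(x)^\perp\le\lambda I$ for these $t$. Let $P$ be a limit of $P_\e$ along a sequence $\e\to 0$. Then $\Nn_0(P)\le\|g\|_{L_1(\mu)}/\lambda$, and $P(x)^\perp R_tg(x)P(x)^\perp\le\lambda I$ for all $t>0$. Finally, $\frac s{t^2}e^{-s/t}\le\frac1te^{-s/(2t)}$, so~\eqref{eq:Q} gives $Q_tg\le 2R_{2t}g$.
\end{proof}

\section{The time scales add up without loss when $q>2$}\label{sec:q}

In this section we prove~\eqref{eq:square q}. Hieber and Pr\"uss~\cite{HP} (see also~\cite[Sec.~10.7]{HNVW}) proved the following. If $-\Lambda$ generates a semigroup of positive contractions on $L_q$, $1<q<\infty$, and $Y$ is a UMD space, then $\Lambda$ has a bounded $H^\infty$ functional calculus on $L_q(Y)$ in every sector of half-angle greater than $\pi/2$. The bound depends only on $q$, $Y$ and the angle. Since $S_q$ is a UMD space~\cite{BouUMD}, this contains the following statement.

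\begin{theorem}[\cite{HP,BouUMD}]\label{thm:multiplier}
Let $\varphi$ be holomorphic on $\Sigma=\{z\ne0:\ |\arg z|<3\pi/4\}$, with polynomial decay at $0$ and at $\infty$, and set $\varphi(0)=0$. Then for every $q\in(1,\infty)$, every generator $\Lambda$ on $(V,\mu)$ and every $u:V\to\Mat$,
$$
\|\varphi(\Lambda)u\|_{L_q(\mu)}\lesssim_q\sup_{z\in\Sigma}|\varphi(z)|\cdot\|u\|_{L_q(\mu)} .
$$
\end{theorem}

\begin{proof}[Proof of~\eqref{eq:square q}]
Write $u=\Rz^*F=\Delta^{-1/2}\nabla^*F$. By Proposition~\ref{prop:riesz} and duality,
\begin{equation}\label{eq:u}
\|u\|_{L_q(\mu)}\lesssim_q\|F\|_{L_q(m)} .
\end{equation}
Set $\psi(z)=z^{1/2}(1+z)^{-2}$ and $y_t=\psi(t\Delta)u=\sqrt t\,Q_t\nabla^*F$. Grouping the times dyadically, we have
\begin{equation}\label{eq:dyadic}
\Sq F\,(\Sq F)^*=\int_0^\infty y_ty_t^*\,\frac{dt}t=\int_1^2\sum_{k\in\Z}y_{2^kt}\,y_{2^kt}^*\,\frac{dt}t .
\end{equation}

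Fix $t\in[1,2]$ and $K\in\N$. Let $\{\delta_k\}$ be independent uniform signs, and write $Y=\sum_{|k|\le K}\delta_ky_{2^kt}$. On $\Sigma$ we have $|\psi(z)|\lesssim\min\{|z|^{1/2},|z|^{-3/2}\}$. Hence the function $\sum_{|k|\le K}\delta_k\psi(2^ktz)$ is bounded on $\Sigma$ by a universal constant. By Theorem~\ref{thm:multiplier}, $\|Y\|_{L_q(\mu)}\lesssim_q\|u\|_{L_q(\mu)}$ for every choice of signs. Since $q/2\ge 1$,
$$
\Bigl\|\sum_{|k|\le K}y_{2^kt}\,y_{2^kt}^*\Bigr\|_{L_{q/2}(\mu)}=\bigl\|\E[YY^*]\bigr\|_{L_{q/2}(\mu)}\le\E\|Y\|_{L_q(\mu)}^2\lesssim_q\|u\|_{L_q(\mu)}^2 .
$$
Let $K\to\infty$ and substitute into~\eqref{eq:dyadic}. The triangle inequality gives
$$
\|\Sq F\|_{L_q(\mu)}^2=\|\Sq F\,(\Sq F)^*\|_{L_{q/2}(\mu)}\lesssim_q\|u\|_{L_q(\mu)}^2,
$$
and~\eqref{eq:square q} follows from~\eqref{eq:u}.
\end{proof}

\section{Entropy controls the time scales when $p<2$}\label{sec:p}

In this section we construct the weight $w$ and prove~\eqref{eq:weight} and~\eqref{eq:square p}, which completes the proof of Theorem~\ref{thm:square}. For $x\in V$ and $s,t>0$ consider the probability densities
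$$
h_{s,x}\eqdef e^{-s\Delta}\left(\frac{\one_{\{x\}}}{\mu(x)}\right)\qquad\text{and}\qquad r_{t,x}\eqdef Q_t\left(\frac{\one_{\{x\}}}{\mu(x)}\right).
$$
They are strictly positive, since $\Delta$ is irreducible. As $Q_t$ is self-adjoint, $Q_tg(x)=\sum_{y}\mu(y)r_{t,x}(y)g(y)$ for every $g$. Define
\begin{equation}\label{eq:def w}
w(e)\eqdef 1+\int_0^\infty\sum_{x\in V}\mu(x)\left(\nabla\sqrt{r_{t,x}}\,(e)\right)^2dt .
\end{equation}

\begin{lemma}\label{lem:entropy}
The weight $w$ satisfies~\eqref{eq:weight}.
\end{lemma}

\begin{proof}
Let $\kappa$ be the kernel of $\Delta$ in~\eqref{eq:generator}. For $h:V\to[0,\infty)$ write
$$
\mathcal I(h)\eqdef\bigl\langle\sqrt h,\Delta\sqrt h\bigr\rangle_\mu=\frac12\sum_{y,z\in V}\mu(y)\kappa(y,z)\left(\sqrt{h(y)}-\sqrt{h(z)}\right)^2 .
$$
Since $(a-b)(\log a-\log b)\ge4(\sqrt a-\sqrt b)^2$ for $a,b>0$,
$$
-\frac d{ds}\sum_{y\in V}\mu(y)h_{s,x}(y)\log h_{s,x}(y)=\langle\Delta h_{s,x},\log h_{s,x}\rangle_\mu\ge4\,\mathcal I(h_{s,x}).
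$$
The sum that is differentiated here is nonnegative, and it tends to $\log(1/\mu(x))$ as $s\to0$. Therefore $\int_0^\infty\mathcal I(h_{s,x})ds\le\frac14\log(1/\mu(x))$.

The function $(a,b)\mapsto(\sqrt a-\sqrt b)^2=a+b-2\sqrt{ab}$ is convex, and hence so is $\mathcal I$. The kernel $st^{-2}e^{-s/t}$ in~\eqref{eq:Q} has integral $1$ in each of the variables $s$ and $t$. Thus
$$
\int_0^\infty\mathcal I(r_{t,x})\,dt\le\int_0^\infty\int_0^\infty\frac s{t^2}e^{-s/t}\,\mathcal I(h_{s,x})\,ds\,dt=\int_0^\infty\mathcal I(h_{s,x})\,ds\le\frac14\log\frac1{\mu(x)} .
$$
Using~\eqref{eq:domination} we conclude that
\[
\sum_{e\in E}m(e)(w(e)-1)\le\sum_{x\in V}\mu(x)\int_0^\infty\mathcal I(r_{t,x})\,dt\le\frac14\sum_{x\in V}\mu(x)\log\frac1{\mu(x)}\le\frac14\log|V|.\qedhere
\]
\end{proof}

The square root in the next lemma is the source of the exponent in Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:weak}
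For every $F:E\to\Mat$ with $F\ge 0$ and every $\lambda>0$,
$$
\Nn_\lambda(\Sq F)\le\frac9\lambda\left\|\sqrt w\,F\right\|_{L_1(m)} .
$$
\end{lemma}

\begin{proof}
Write $\rho=\sqrt w$, and move the mass of $\rho F$ from the edges to the vertices by setting
$$
g(y)=\frac1{2\mu(y)}\sum_{e\ni y}m(e)\rho(e)F(e).
$$
Then $g\ge 0$ and $\|g\|_{L_1(\mu)}=\|\rho F\|_{L_1(m)}$. Let $P$ be given by Proposition~\ref{prop:maximal} for $g$ and $\lambda$.

Fix $x\in V$ and $t>0$. We have $\nabla r_{t,x}(e)=\alpha(e)\beta(e)$, where
$$
\alpha(e)=\sqrt{r_{t,x}(e^+)}+\sqrt{r_{t,x}(e^-)}\qquad\text{and}\qquad\beta(e)=\nabla\sqrt{r_{t,x}}\,(e).
$$
It follows that
$$
(Q_t\nabla^*F)(x)=\sum_{e\in E}m(e)\nabla r_{t,x}(e)F(e)=\mathsf A\mathsf B,
$$
where $\mathsf A$ is the block row and $\mathsf B$ is the block column whose blocks are
$$
\mathsf A_e=\sqrt{m(e)\rho(e)}\,\alpha(e)F(e)^{1/2}\qquad\text{and}\qquad\mathsf B_e=\sqrt{\frac{m(e)}{\rho(e)}}\,\beta(e)F(e)^{1/2}.
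$$
Now,
$$
\mathsf A\mathsf A^*\le2\sum_{e\in E}m(e)\rho(e)\bigl(r_{t,x}(e^+)+r_{t,x}(e^-)\bigr)F(e)=4\sum_{y\in V}\mu(y)r_{t,x}(y)g(y)=4Q_tg(x).
$$
By the choice of $P$, the operator norm of $P(x)^\perp\mathsf A$ is therefore at most $\sqrt{8\lambda}$. Hence
$$
\bigl\|P(x)^\perp(Q_t\nabla^*F)(x)\bigr\|_2^2\le8\lambda\|\mathsf B\|_2^2=8\lambda\sum_{e\in E}\frac{m(e)}{\rho(e)}\left(\nabla\sqrt{r_{t,x}}\,(e)\right)^2\Tr F(e).
$$
Integrate this inequality over $t$ and average it over $x$. By~\eqref{eq:def w} we get
\begin{equation}\label{eq:good part}
\|P^\perp\Sq F\|_{L_2(\mu)}^2\le8\lambda\sum_{e\in E}\frac{m(e)w(e)}{\rho(e)}\Tr F(e)=8\lambda\|\rho F\|_{L_1(m)} .
\end{equation}
On the other hand, the operator $P(x)\Sq F(x)$ has rank at most $\rank P(x)$. So, by~\eqref{eq:counting} and~\eqref{eq:good part},
\[
\Nn_\lambda(\Sq F)\le\Nn_0(P)+\Nn_\lambda(P^\perp\Sq F)\le\frac{\|\rho F\|_{L_1(m)}}\lambda+\frac{8\|\rho F\|_{L_1(m)}}\lambda .\qedhere
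\]
\end{proof}

\begin{proof}[Proof of~\eqref{eq:square p}]
By~\eqref{eq:L2} and Lemma~\ref{lem:weak}, we may apply Lemma~\ref{lem:interpolation} with $U=\Sq$, $\rho=\sqrt w$ and $K=9$. Its conclusion is~\eqref{eq:square p}, since $\rho^{2/p-1}=w^{1/p-1/2}$.
\end{proof}

\section{Cubes and Laakso graphs are extremal}\label{sec:lower}

The lower bounds in Corollary~\ref{cor:sharp} are not new. We recall their short derivation.

\begin{proof}[Proof of Corollary~\ref{cor:sharp}]
The upper bounds are Theorem~\ref{thm:main}. Both $L_p$ and $S_p$ contain $\ell_p$ isometrically, so it suffices to bound $c_2^n(\ell_p)$ from below for $p\neq 2$ and large $n$.

If $p<2$, take $k=\lfloor\log_2n\rfloor$ and $M=\{0,1\}^k\subseteq\ell_p$. By Enflo's inequality~\cite{Enf}, in any image of the cube in Hilbert space the mean square length of a main diagonal is at most $k$ times that of an edge. Hence $c_2(M)\ge k^{1/p-1/2}$.

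If $p>2$, let $G$ be the largest Laakso graph with at most $n$ vertices, so that $\log|G|\asymp\log n$. Markov $2$-convexity of Hilbert space gives $c_2(G)\gtrsim\sqrt{\log n}$; see~\cite[Sec.~3]{MN}, and~\cite{Laa} for the original proof. The Laakso graphs are uniformly doubling, so by a theorem of Gupta, Krauthgamer and Lee~\cite{GKL}, $G$ embeds into $\ell_p$ with distortion $O_p\bigl((\log n)^{1/p}\bigr)$. The image $M$ of this embedding satisfies $c_2(M)\gtrsim_p(\log n)^{1/2-1/p}$.
\end{proof}

\section{Discussion and open problems}

Inequality~\eqref{eq:markov} holds in every space that is uniformly convex of power type $q$. Our proof of Theorem~\ref{thm:square} is more restrictive, since it uses the order and the spectral calculus of matrices. Suppose that $X$ is uniformly smooth of power type $r$ and uniformly convex of power type $q$. Is it true that
$$
c_2^n(X)\lesssim_X(\log n)^{\frac1r-\frac1q}\,?
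$$
Theorem~\ref{thm:main} confirms this for $L_p$ and $S_p$. By Section~\ref{sec:reduction}, it would suffice to prove the corresponding version of Theorem~\ref{thm:network}.

We did not try to optimize $C_p$, and the constant that our argument gives tends to infinity as $p\to1$. Thus we do not recover the theorem of Chang, Naor and Ren~\cite{CNR} for $L_1$, and we leave open whether $c_2^n(S_1)\lesssim\sqrt{\log n}$.

Finally, the duality in Section~\ref{sec:reduction} produces a Markov chain because the target is Hilbertian. What is the growth rate of the worst distortion of an $n$-point subset of $L_p$ in $L_r$, when $r$ lies strictly between $p$ and $2$? For $1<p<\infty$, does its exponent tend to $0$ as $r\to p$?

\end{document}
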